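# Polynomial-time density estimation for location mixtures with unknown or non-normal noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A location mixture in dimension $d$ is obtained by choosing one of $k$ centres at random and adding noise with independent, identically distributed coordinates. We show that its density can be estimated with $L_1$ error $\varepsilon$ using $(dk/\varepsilon)^{O(1)}$ observations and operations, with no separation between the centres and no lower bound on the weights. Such a result has been available for normal noise. Here the noise density may be unknown, asymmetric and heavy-tailed, provided it lies in a nonparametric smoothness class and the centres lie in a fixed cube. If the noise density is known, the centres may be arbitrary, and slightly more than finite Fisher information suffices. The estimator corrects product-form starts within small spaces of functions. These spaces are found from estimable upper bounds for second moment operators. For unknown noise that may differ between coordinates, no statistical query method runs in polynomial time.

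**Key words:** *computational complexity, correction factor, heavy tails, location mixtures, semiparametric density estimation, tensor trains*

## 1. Introduction and summary

Suppose that independent copies of $X=\theta_I+Z\in\mathbb R^d$ are observed. The label $I$ equals $i$ with probability $w_i$. The noise $Z$ is independent of $I$, and its coordinates are independent with density $\rho$. Thus $X$ has density

$$f=\sum_{i=1}^k w_if_i,\qquad f_i(x)=\prod_{j=1}^d\rho(x_j-\theta_{ij}).\tag{1.1}$$

We wish to estimate $f$ when both $d$ and $k$ are large. Centres may nearly coincide and weights may be tiny, so the components cannot in general be recovered. Can $f$ nevertheless be estimated in time polynomial in $d$, $k$ and the inverse accuracy? For normal $\rho$ this long-standing question was recently answered by Do & Dao (2026). For other noise densities, known or unknown, it has to our knowledge remained open.

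We answer it under either of two conditions. Here $A\ge1$ and $0<s\le1$ are constants, and $\|\cdot\|$ is the $L_2$ norm.

**(U)** The density $\rho$ is *unknown*. It is positive and twice continuously differentiable, and
$$|(\log\rho)'(x)|\le A,\qquad |(\log\rho)''(x)|\le \frac A{1+|x|},\qquad \int|x|^s\rho(x)\,dx\le A.$$
Also $|\theta_{ij}|\le A$ for all $i,j$.

**(K)** The density $\rho$ is *known*, and $\psi=\sqrt\rho$ has a weak derivative with
$$\|\psi'\|\le A,\qquad \|\psi'(\cdot-z)-\psi'\|\le A|z|^s\quad\text{for }|z|\le1.$$
The centres are arbitrary.

**Theorem.** *Assume (U) or (K). Given $d$, $k$ and $0<\varepsilon\le\frac12$, one can compute from $(dk/\varepsilon)^C$ observations, in $(dk/\varepsilon)^C$ operations, a probability density $\hat f$ such that*
$$\Pr\Bigl\{\int|\hat f-f|\le\varepsilon\Bigr\}\ge0.9 .$$
*It can be evaluated at any point within the same bound. Under (U), the procedure and $C$ depend only on $A$ and $s$. Under (K), they depend only on $\rho$.*

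Operations are those of real arithmetic and linear algebra, together with elementary functions and random draws. Under (K), the fixed-dimensional integrals of known functions in Section 4B count as single operations.

The class (U) contains the logistic, Cauchy and Student densities. It also contains their normalised products with $e^{g}$, whenever $g$, $g'$ and $xg''$ are bounded, so no symmetry or unimodality is involved. Condition (K) has no tail requirement. It holds for the normal, logistic, Cauchy, Student and Gumbel densities with $s=1$, for the Laplace density with $s=\frac12$, and for gamma densities of shape greater than 2.

The basic plan is to find spaces of polynomial dimension that nearly contain the functions $\sqrt{f_i}$. This would be a principal components problem if we could estimate an operator like $\sum_iw_i\sqrt{f_i}\otimes\sqrt{f_i}$. Averages of the data, however, only estimate quantities linear in the $f_i$. With normal noise one can split an observation into conditionally independent copies $X\pm Z'$, and this is special to the normal law.

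We use two substitutes. Low frequencies of $X$ yield exactly independent, but very weak, replicates. These are enough to discard observations from distant components. For the components that remain we estimate an *upper bound* for the desired operator. An upper bound suffices as long as its trace is polynomial, and under (U) it can be built from two values of the modulus of the characteristic function of $\rho$.

Section 2 gives the linear algebra. Section 3 constructs the weak replicates and uses them to select observations near a given one. Section 4 provides a start and an upper bound for each coordinate, and Section 5 combines these into a space for the correction. The estimator is fitted in Section 6. Section 7 shows that the unknown density must be common to the coordinates, and records the limits of the result.

For normal noise, Diakonikolas & Kane (2020) obtained quasi-polynomial time, and Diakonikolas & Kane (2024) obtained polynomial time for centres in a ball of radius $O(\sqrt{\log k})$. Do & Dao (2026) removed that restriction, using a pair test, anchors, Gaussian splitting and Hermite expansions. The normal case of our theorem is therefore theirs.

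Outside the normal family, the methods of Feldman, O'Donnell & Servedio (2006, Section 7; 2008) need no separation but are polynomial only for fixed $k$. Dasgupta et al. (2005) and Chaudhuri & Rao (2008) treat heavy-tailed product noise under separation. Li & Liu (2022) treat separated translates of a given Poincaré distribution. Kalavasis et al. (2026) allow very close centres when the characteristic function of a known $Z$ is bounded below by an inverse polynomial in $d$ and the frequency. That condition fails in (1.1), where its value at $(1,\ldots,1)$ is exponentially small in $d$. Location mixtures with unknown symmetric noise, in one dimension and with few components, were studied by Bordes, Mottelet & Vandekerkhove (2006) and Hunter, Wang & Hettmansperger (2007).

Several of our tools are borrowed. Recursive compression of moment tensors, and its use on differences of observations, come from Li & Liu (2022) and Diakonikolas & Kane (2024). Our spaces are stored as the tensor trains of Oseledets (2011). Estimating a correction factor by weighting observations with the reciprocal of a start density is the technique of Hjort & Glad (1995). The last step uses the positive semidefinite models of Marteau-Ferey, Bach & Rudi (2020); for such fitting of Gaussian mixtures see also arXiv:2612.38154.

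## 2. Tracking a product vector

We first fix conventions. The positive constants $C,c$ may change from line to line and have the dependence stated in the theorem. The parameter $L$ is at least $\log(dk)$ and at least a large constant. In the end it will be a multiple of $\log(dk/\varepsilon)$. Component $i$ is *heavy* if $w_i\ge e^{-L}$. *Cost* counts both observations and operations, and a procedure that exceeds its stated cost is abandoned.

Each step uses fresh observations. By Hoeffding's inequality, the mean of a variable bounded by $e^{CL}$ can be estimated within $e^{-CL}$ at cost $e^{O(L)}$, with failure probability at most $\exp(-ce^L)$. We call events of such small probability *negligible*. Only $e^{O(L)}$ of them arise, and we argue outside their union.

For a vector $v$, write $[v]=vv^{\mathsf T}$. The order $\preceq$ is that of quadratic forms.

Let $H_1,\ldots,H_d$ be Euclidean spaces and let $\eta>0$. Starting from $U_0=\mathbb R$, we construct spaces $U_m\subset U_{m-1}\otimes H_m$. At step $m$ there is an operator $M_m\succeq0$ on $H_1\otimes\cdots\otimes H_m$. Its compression to $U_{m-1}\otimes H_m$ is estimated by a symmetric matrix, with error at most $\eta$ in operator norm. The eigenvectors of the estimate with eigenvalue at least $2\eta$ span $U_m$.

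**Lemma.** *One has $\dim U_m\le\min\{\operatorname{rank}M_m,\ \eta^{-1}\operatorname{tr}M_m\}$.*

*Further, let $u_j\in H_j$ be unit vectors, put $u^m=u_1\otimes\cdots\otimes u_m$, and let $\beta>0$. Suppose that for every $m\le m_0$ there is a vector $\tilde u^m$ with*
$$\beta[\tilde u^m]\preceq M_m,\qquad \|\tilde u^m-u^m\|^2\le\eta/\beta.$$
*Then $\operatorname{dist}(u^{m_0},U_{m_0})^2\le8d\eta/\beta$.*

**Proof:** The quadratic form of $M_m$ is at least $\eta$ on unit vectors of $U_m$, which gives the dimension bounds.

Let $Q_m$ project onto the orthogonal complement of $U_m$ in $U_{m-1}\otimes H_m$. Then $Q_mM_mQ_m$ has norm at most $3\eta$. Hence $\|Q_m\tilde u^m\|^2\le3\eta/\beta$ and $\|Q_mu^m\|^2\le8\eta/\beta$. Now sum the identities
$$\operatorname{dist}(u^m,U_m)^2=\operatorname{dist}(u^{m-1},U_{m-1})^2+\|Q_mu^m\|^2.\qquad\square$$

An orthonormal basis of $U_m$ is stored through its coefficients in $U_{m-1}\otimes H_m$. Values of the basis functions, and compressions of product operators, are then computed by successive matrix multiplications. No exponentially long vector is written down.

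## 3. Selecting nearby observations

**3A. Low frequencies.** Put
$$\delta(\theta)=\min(|\theta|,1),\qquad \Delta_{il}=\sum_j\delta(\theta_{lj}-\theta_{ij})^2.$$
Let $\gamma$ be the squared modulus of the characteristic function of $\rho$. Fix $0<\xi\le1/(2A)$ such that $\gamma\ge\frac12$ on $[-4\xi,4\xi]$. Under (U) this can be done knowing only $A$ and $s$, since the characteristic function at $t$ is within $2A|t|^s$ of 1.

We need frequencies $\xi_1,\ldots,\xi_q\in[0,\xi]$ such that
$$\frac1q\sum_{a=1}^q\sin^2(\xi_a\theta)\ge c\,\delta(\theta)^2\quad\text{for every }\theta=\theta_{lj}-\theta_{ij}.\tag{3.1}$$
Under (U), take $q=1$ and $\xi_1=\xi$. Under (K), draw $q=e^{CL}$ independent uniform frequencies. For $\theta\ne0$ the variables $\sin^2(\xi_a\theta)/\delta(\theta)^2$ lie in $[0,1]$ and have mean bounded away from zero. Thus (3.1) fails with negligible probability.

Let $\mu$ be the uniform law on pairs $(a,\sigma)\in\Omega=\{1,\ldots,q\}\times\{-1,1\}$. Two observations $\tilde X,X$ are compared through a random vector $Y\in\Omega^d$. First choose a uniformly random set $S\subset\{1,\ldots,d\}$ of *spared* coordinates. For $j\in S$, draw $Y_j$ from $\mu$. For $j\notin S$, draw it from the $\mu$-density
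$$1+\frac{\sigma\sin\{\xi_a(X_j-\tilde X_j)\}}{2\gamma(\xi_a)}.\tag{3.2}$$
These draws are conditionally independent. The spared coordinates of $X$ are not used.

If $\tilde X\sim f_i$ and $X\sim f_l$ are independent, then $Y$ has $\mu^d$-density $\prod_j(1+4z_j)$, where
$$z_j(a,\sigma)=\tfrac1{16}\,\sigma\sin\{\xi_a(\theta_{lj}-\theta_{ij})\}.$$

**3B. A pair test.**

**Proposition 1.** *There is a constant $C_1$ with the following property. For $D\ge L$, one can construct a set $\mathcal A\subset\Omega^d$, and decide membership in it, at cost $e^{CD}$. For independent $\tilde X\sim f_i$ and $X\sim f_l$,*
$$\begin{aligned}\Pr(Y\notin\mathcal A)&\le e^{-D}&&\text{if }l=i,\\ \Pr(Y\in\mathcal A)&\le2e^{-D}&&\text{if }\Delta_{il}\ge C_1D\text{ and }w_iw_l\ge e^{-2D}.\end{aligned}$$

**Proof:** Define
$$g_a(x)=\frac{\sin\xi_ax}{\gamma(\xi_a)},\qquad g_{aa'}(x)=\frac{\cos(\xi_a-\xi_{a'})x}{2\gamma(\xi_a-\xi_{a'})}-\frac{\cos(\xi_a+\xi_{a'})x}{2\gamma(\xi_a+\xi_{a'})}.$$
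Both are bounded by 2. Take two independent observations from $f$. For each $j$, with $x=X_j-\tilde X_j$, draw $(Y_j',Y_j'')$ from the $\mu\otimes\mu$-density
$$1+\tfrac1{16}\sigma g_a(x)+\tfrac1{16}\sigma'g_{a'}(x)+\tfrac1{256}\sigma\sigma'g_{aa'}(x).\tag{3.3}$$
This is positive. Given the labels $(i,l)$, its mean is $\{1+z_j(a,\sigma)\}\{1+z_j(a',\sigma')\}$. So $Y'$ and $Y''$ are independent given the labels, and the first $m$ coordinates of each have density $p^m_{il}=\prod_{j\le m}(1+z_j)$.

Run the recursion of Section 2 with $H_j=L_2(\mu)$. Let $F_m(y)$ be the vector of values of an orthonormal basis of $U_m$. For a level $B$ chosen below, set
$$E_m=\{\|F_m\|^2\le B\},\qquad M_m=\sum_{i,l}w_iw_l\,[1_{E_{m-1}}p^m_{il}].$$
For product basis functions $\phi,\phi'$ of $U_{m-1}\otimes H_m$,
$$\langle\phi,M_m\phi'\rangle=\mathrm E\,(1_{E_{m-1}}\phi)(Y')\,(1_{E_{m-1}}\phi')(Y'').$$
The variable on the right is bounded by $2qB$, and $M_m$ has rank at most $k^2$. The recursion therefore costs $e^{O(D)}$ whenever $B$ and $1/\eta$ are $e^{O(D)}$. Also $\int\|F_m\|^2d\mu^m\le k^2$. Put
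$$\mathcal A=\{y:\ \|F_m(y)\|^2\le e^{3D}\text{ for all }m\le d\}.$$
If $l=i$ then $Y\sim\mu^d$, and Markov's inequality gives $\Pr(Y\notin\mathcal A)\le dk^2e^{-3D}\le e^{-D}$.

Next consider a distant pair, and drop its subscripts. By (3.1), for large $C_1$ there is a first $m$ at which $\Sigma=\sum_{j\le m}\int z_j^2\,d\mu$ reaches $2D$. Then $\Sigma\le3D$. Each $z_j$ is symmetrically distributed, so for $m'\le m$
$$1\le\|p^{m'}\|^2\le e^\Sigma,\qquad\int(p^{m'})^4\le e^{7\Sigma},\qquad\|1_{E_{m'-1}^c}p^{m'}\|^4\le e^{7\Sigma}k^2/B.$$
Apply the lemma with $\beta=e^{-2D}$, $u^{m'}=p^{m'}/\|p^{m'}\|$ and $\tilde u^{m'}=1_{E_{m'-1}}u^{m'}$. Choosing first $1/\eta$ and then $B$ as large powers of $e^D$, we obtain
$$u^m=\phi+\phi^\perp,\qquad\phi\in U_m,\quad\|\phi\|\le1,\quad\|\phi^\perp\|\le e^{-25D}.$$
The density of $(Y_1,\ldots,Y_m)$ has norm at most $e^{8\Sigma}\le e^{24D}$. Hence $\Pr\{|\phi^\perp(Y)|>1\}\le e^{-D}$. By symmetry again,
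$$\mathrm E\frac1{p^m(Y)}=\prod_{j\le m}\int\frac{1+4z_j}{1+z_j}\,d\mu=\prod_{j\le m}\int\frac{1-4z_j^2}{1-z_j^2}\,d\mu\le e^{-3\Sigma}.$$
Thus $\Pr\{p^m(Y)<e^{2\Sigma}\}\le e^{-D}$. Outside these two events,
$$\|F_m(Y)\|\ge\phi(Y)\ge e^{3\Sigma/2}-1>e^{3D/2},$$
and so $Y\notin\mathcal A$. $\square$

**3C. Anchors.** Construct two tests $\mathcal A_1,\mathcal A_2$, with $D=4L$ and $D=KL$ respectively. The constant $K\ge4$ is chosen in Section 5. Fix an observation $\tilde X$, called the *anchor*, and for either test write $\alpha_l=\Pr(Y\in\mathcal A\mid\tilde X,I=l)$. The anchor is *good for $i$* if, for both tests,
$$1-\alpha_i+\sum_{l:\ \Delta_{il}\ge C_1D}w_l\alpha_l\le e^{-D/2}.\tag{3.4}$$

If $i$ is heavy and $\tilde X\sim f_i$, the left side has mean at most $3e^{-D}+ke^{L-2D}\le4e^{-D}$. An observation from $f$ is therefore good for $i$ with probability at least $\frac12e^{-L}$. We draw $\lceil e^{2L}\rceil$ anchors. Outside a negligible event, every heavy component has a good one.

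The constructions of Sections 4 and 5 are run for every anchor. In their analysis we fix a heavy $i$ and an anchor that is good for it.

Use the first test, and let $\nu_l\propto w_l\alpha_l$ be the law of the label of an accepted observation. Acceptance has probability at least $\frac12e^{-L}$, so (3.4) gives
$$\sum_l\nu_l\Delta_{il}\le4C_1L+2de^{-L}\le CL.$$
Given acceptance and $j\in S$, the coordinate $X_j$ has density
$$r_j=\sum_l\nu_{lj}\,\rho(\cdot-\theta_{lj}),\qquad\nu_{lj}\propto w_l\Pr(Y\in\mathcal A_1\mid\tilde X,I=l,j\in S).\tag{3.5}$$
This holds because a spared $X_j$ is independent of $Y$ given the label. We can sample from $r_j$ at cost $e^{CL}$.

Given the anchor and the label, the $Y_j$ are independent, with $\mu$-densities between $\frac12$ and $\frac32$. Conditioning on $j\in S$ replaces the $j$th density by 1. The probability in (3.5) therefore lies between $\frac23\alpha_l$ and $2\alpha_l$, and $\nu_{lj}\le3\nu_l$. It follows that
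$$\kappa_j^2=\frac1d+\sum_l\nu_{lj}\,\delta(\theta_{lj}-\theta_{ij})^2\quad\text{satisfies}\quad\sum_j\kappa_j^2\le CL.\tag{3.6}$$

## 4. A start for each coordinate

In the next proposition, $e_j$ is the square root of a start density and $b_j$ estimates the first order correction to it. The mean of $\Gamma_j$ bounds the square of that correction. Put
$$\delta_{lj}^2=\kappa_j^2+\delta(\theta_{lj}-\theta_{ij})^2\le3.$$

**Proposition 2.** *At cost $e^{CL}$ one can construct, for each $j$, a space $H_j\subset L_2(\mathbb R)$ of dimension at most $e^{CL}$, a unit vector $e_j\in H_j$, and statistics $b_j(x)$ and $\Gamma_j(x)$. Here $b_j(x)$ lies in $H_j^0=H_j\ominus e_j$, and $\Gamma_j(x)$ is a symmetric operator on $H_j^0$. Write $\bar b_{lj},\bar\Gamma_{lj}$ for their means under $\rho(\cdot-\theta_{lj})$, and $P$ for the projection onto $H_j^0$. Then:*

*(a) For every $l$, $\ \bar\Gamma_{lj}\succeq2[\bar b_{lj}]$ and $\operatorname{tr}\bar\Gamma_{lj}\le C\delta_{lj}^2$.*

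*(b) Under every component, $\mathrm E\langle v,b_j(X_j)\rangle^2\le C\|v\|^2$. The Hilbert–Schmidt norm of $\Gamma_j(x)$ is at most $C$.*

*(c) There is a vector $\psi_j\in H_j$, of norm at most 1 and within $e^{-3L}$ of $\sqrt{\rho(\cdot-\theta_{ij})}$, such that*
$$[P\psi_j]\preceq C\bar\Gamma_{ij},\qquad\|\psi_j-e_j-\bar b_{ij}\|\le C\kappa_j^{1+s}.$$

*The constants do not depend on $K$.*

**4A. Proof for unknown noise.** Divide $[-x_0,x_0]$ into cells of width $h$, and treat its complement as one further cell. Let $n$ be the number of cells. Let $H_j\cong\mathbb R^n$ be spanned by the normalised indicators of the inner cells and of $(x_0,x_0+1]$, the latter representing the outer cell. Products, ratios and square roots of vectors are taken cellwise.

Let $p_l$ and $r$ be the vectors of cell probabilities of $\rho(\cdot-\theta_{lj})$ and $r_j$, and put $\psi_j=\sqrt{p_i}$. A translate of $\rho$ varies by a factor at most $e^{Ah}$ on an inner cell. Its mass in the outer cell is at most $A(x_0-A)^{-s}$. Taking $x_0$ and $1/h$ to be large powers of $e^L$ therefore puts $\psi_j$ within $e^{-3L}$ of $\sqrt{\rho(\cdot-\theta_{ij})}$.

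Estimate each entry of $r$ within $\iota'$, add $\iota'$ to each estimate, and renormalise. For small enough $\iota'=e^{-CL}$ the resulting vector $\hat r$ satisfies
$$r\le2\hat r,\qquad\|(r-\hat r)/\sqrt{\hat r}\|^2\le Cn\iota'\le\iota:=1/(nd^2).$$
Set
$$e_j=\sqrt{\hat r},\qquad b_j(x)=P\bigl\{1_{\mathrm{cell}(x)}/(2\sqrt{\hat r})\bigr\}.$$
Up to centring and scaling, this is a binned Hjort–Glad estimator of the correction to $\hat r$. Its mean is $\bar b_{lj}=(p_l-\hat r)/(2\sqrt{\hat r})$.

*The correction factors are smooth.* Let $t_l^2=\sum_{l'}\nu_{l'j}(\theta_{lj}-\theta_{l'j})^2$. Since the centres are bounded, $t_l\le C\delta_{lj}$. By (U), the function $\log\rho(x-\theta')-\log\rho(x-\theta)$ is bounded by $A|\theta-\theta'|$, and its derivative by $C|\theta-\theta'|/(1+|x|)$. Exponentiate, average over $\theta'$ and take reciprocals. For $Q_l=\rho(\cdot-\theta_{lj})/r_j$ this gives
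$$c\le Q_l\le C,\qquad|Q_l-1|\le Ct_l,\qquad|Q_l'(x)|\le Ct_l/(1+|x|).$$

Give each inner cell the position $y=\operatorname{arsinh}(\text{midpoint})$. Let $\mathcal L$ consist of the vectors that are bounded by 1 and are 1-Lipschitz in $y$ on the inner cells. Each entry of $p_l/r$ is an average of $Q_l$ over a cell. So both $u_l=p_l/r-1$ and $\sqrt{1+u_l}-1$ belong to $Ct_l\mathcal L$.

*One operator dominates all such factors.* We construct $\Lambda$ with
$$\operatorname{tr}\Lambda\le C,\qquad[\sqrt{\hat r}\,u]\preceq\Lambda\quad\text{for all }u\in\mathcal L.\tag{4.1}$$
Consider the dyadic intervals of the $y$-axis of lengths $2^{-m}$, $m\ge0$, down to the level that separates the cells. Choose a representative cell in each occupied interval and telescope. This writes
$$\sqrt{\hat r}\,u=\sum_ac_av_a,\qquad v_a=\sqrt{\hat r}\,1_a,\qquad|c_a|\le\tau_a,$$
where $\tau_a=C2^{-m}$ for an interval $a$ of level $m$. The outer cell is one more term, with $\tau_a=1$. By Cauchy–Schwarz, the second part of (4.1) holds for
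$$\Lambda=\Bigl(\sum_a\tau_a\|v_a\|\Bigr)\sum_a\tau_a[v_a]/\|v_a\|.$$
Its trace is $(\sum_a\tau_a\|v_a\|)^2$. Cauchy–Schwarz within each unit interval gives
$$\sum_a\tau_a\|v_a\|\le1+C\sum_m2^{-m/2}\sum_{z\in\mathbb Z}\hat r(z\le y<z+1)^{1/2}.$$
The moment condition gives $r(z\le y<z+1)\le Ce^{-s|z|}$. Replacing $r$ by $\hat r$ changes the last sum by at most $(n\iota)^{1/2}\le1$. This proves (4.1).

Now
$$\bar b_{lj}=\tfrac12\sqrt{\hat r}\,u_l+(1+u_l)\frac{r-\hat r}{2\sqrt{\hat r}},$$
$$\psi_j-e_j=\sqrt{\hat r}\,(\sqrt{1+u_i}-1)+\sqrt{1+u_i}\,(\sqrt r-\sqrt{\hat r}).$$
In each line the last term has squared norm at most $C\iota$. Therefore
$$[\bar b_{lj}]\preceq C(t_l^2P\Lambda P+\iota P),\qquad[P\psi_j]\preceq C(t_i^2P\Lambda P+\iota P).\tag{4.2}$$
Subtracting the two lines also gives $\|\psi_j-e_j-\bar b_{ij}\|\le C(t_i^2+\sqrt\iota)\le C\kappa_j^2\le C\kappa_j^{1+s}$.

*The size $t_l^2$ can be estimated.* Let $\zeta(x)=\gamma(\xi)^{-1/2}(\cos\xi x,\sin\xi x)$. Its mean under component $l$ lies on the unit circle, at angle $\xi\theta_{lj}$ plus a constant. Let $\hat\zeta$ estimate its mean under $r_j$ within $1/d$, and put
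$$\chi(x)=1+C/d-\langle\hat\zeta,\zeta(x)\rangle.$$
The mean of $\chi$ under component $l$ equals $\sum_{l'}\nu_{l'j}\{1-\cos\xi(\theta_{lj}-\theta_{l'j})\}$ plus a nonnegative term of order $1/d$. Since $2A\xi\le1$, it lies between $ct_l^2$ and $t_l^2+C/d$. This remains true if the value used for $\gamma(\xi)$ lies in $[\frac12,1]$ and is wrong by at most $1/d$.

Finally set $\Gamma_j(x)=C_2\{\chi(x)P\Lambda P+\iota P\}$ with $C_2$ large. Then (4.1) and (4.2) give (a) and (c). Part (b) holds because $p_l\le C\hat r$, $\chi$ is bounded and $n\iota\le1$. $\square$

**4B. Proof for known noise.** Wiener's lemma states that if the Fourier transform of an integrable function has no zero on a compact interval, then its reciprocal agrees there with the transform of an integrable function (Katznelson, 2004, Chapter VIII). Applied on $[-4\xi,4\xi]$, it gives a real $J\in L_1$ such that
$$\mathrm E\,(J*F)(\theta+Z_1)=F(\theta)\tag{4.3}$$
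for every bounded continuous $F$ with spectrum in $[-3\xi,3\xi]$.

Write $\operatorname{sinc}x=(\sin x)/x$ and $\omega(\theta)=1-\operatorname{sinc}\xi\theta$. Then $c\delta^2\le\omega\le C\delta^2$.

Choose $x_0$ with $\Pr(|Z_1|\le x_0)\ge\frac12$, and draw $\lceil e^{2L}\rceil$ observations. Take as *candidates* the points of a grid of mesh $e^{-3L}/A$ that lie within $x_0+1$ of one of their $j$th coordinates. Outside a negligible event, some candidate is within $e^{-3L}/A$ of $\theta_{ij}$. Let $H_j$ be spanned by the translates of $\psi$ to the candidates, and let $\psi_j$ be the projection of $\psi(\cdot-\theta_{ij})$ onto $H_j$. The projection error is at most $e^{-3L}$.

By (4.3), samples from $r_j$ let us estimate $\sum_l\nu_{lj}\omega(\theta_{lj}-z)$ within $1/d$ at every candidate $z$. Let $c_j$ minimise the estimate. Comparison with the candidate nearest $\theta_{ij}$ gives $\sum_l\nu_{lj}\delta(\theta_{lj}-c_j)^2\le C\kappa_j^2$. The triangle inequality then gives $\delta(\theta_{ij}-c_j)\le C\kappa_j$.

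Move the origin to $c_j$, and put $e_j=\psi$. Write $\psi_{(z)}=\psi(\cdot-z)$ and $\tau(\theta)=\xi^{-1}\sin\xi\theta$. Define operators on $L_2(\mathbb R)$ by
$$\Lambda=[\psi']+\int_{-1}^1[\psi'_{(z)}-\psi']\frac{dz}{|z|},$$
$$\Theta(\theta)=C_2\,\omega(\theta)\Bigl\{\Lambda+\int\operatorname{sinc}^2\{\xi(\theta-z)\}\bigl([\psi_{(z)}]+[\psi'_{(z)}]\bigr)\,dz\Bigr\}.$$
By (K), $\operatorname{tr}\Theta(\theta)\le C\delta(\theta)^2$. The function $\tau$ and all matrix entries of $\Theta$ are bounded, with spectrum in $[-3\xi,3\xi]$. Set
$$b_j=-(J*\tau)\,P\psi',\qquad\Gamma_j=P(J*\Theta)P.$$
These are bounded in norm and in trace norm respectively, which gives (b). Their means at location $\theta$ are $-\tau(\theta)P\psi'$ and $P\Theta(\theta)P$. Since $\tau^2\le C\omega$, part (a) holds for large $C_2$.

For (c), let $\theta=\theta_{ij}$. Take $v\in H_j^0$ and put $F(z)=\langle v,\psi_{(z)}\rangle$, so that $F(0)=0$. If $|\theta|\le1$, Cauchy–Schwarz gives
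$$F(\theta)^2\le2\theta^2F'(0)^2+\theta^2\int_{-1}^1\{F'(z)-F'(0)\}^2\frac{dz}{|z|}\le2\theta^2\langle v,\Lambda v\rangle.$$
If $|\theta|>1$, use $F(\theta)^2\le2\int_\theta^{\theta+1}(F^2+F'^2)$ and $\omega(\theta)\ge c$. In both cases $F(\theta)^2\le C\langle v,\Theta(\theta)v\rangle$, which is the first assertion.

Because $\psi'\perp\psi$, the vector $\psi_j-e_j-\bar b_{ij}$ is the projection onto $H_j$ of $\psi_{(\theta)}-\psi+\tau(\theta)\psi'$. By (K) its norm is at most $C\delta(\theta)^{1+s}\le C\kappa_j^{1+s}$. $\square$

## 5. A space for the correction

From here on the two cases are treated together.

**Proposition 3.** *Let $K$ be a sufficiently large constant. From an anchor that is good for the heavy component $i$, one can construct at cost $e^{CL}$ a space $V\subset L_2(\mathbb R^d)$ with*
$$\dim V\le e^{CL},\qquad\operatorname{dist}(\sqrt{f_i},V)\le e^{-L}.$$
*An orthonormal basis of $V$ can be evaluated at the same cost.*

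**Proof:** We shall choose a small constant $\lambda\in(0,1)$, then $\eta=e^{-O(L)}$, and last of all $K$. Write $D=KL$. Apart from cost bounds, the constants $C$ in this proof do not depend on $K$.

*Step 1: positive operators.* Let $T_z$ fix $e_j$ and multiply $H_j^0$ by $z$. We use the same symbol for tensor products of these maps. Relative to $H_j=\mathbb Re_j\oplus H_j^0$, put
$$G_j(x)=\begin{pmatrix}1&b_j(x)^{\mathsf T}\\ b_j(x)&\Gamma_j(x)\end{pmatrix}.$$
By Proposition 2(a), its mean $\bar G_{lj}$ under every component is positive semidefinite.

Compare a fresh $X$ with the anchor as in Section 3A, and let $W=1\{Y\in\mathcal A_2\}$. Set $N_j=T_\lambda G_j(X_j)T_\lambda$ for $j\in S$, and $N_j=[e_j]$ for $j\notin S$.

For the analysis, define $W^\circ$ to be 1 if $I=i$, to be 0 if $\Delta_{iI}\ge C_1D$, and to be $W$ otherwise. By (3.4), $\Pr(W\ne W^\circ)\le e^{-D/2}$. We apply the recursion of Section 2 to
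$$M_m=\mathrm E\,W^\circ N_1\otimes\cdots\otimes N_m.$$

Given $I$ and $S$, the weight $W^\circ$ is independent of the spared coordinates. Each conditional mean is therefore a number in $[0,1]$ times a tensor product of positive semidefinite operators. Keeping only the terms with $I=i$, and writing $T=T_{\lambda/2}$, we get
$$M_m\succeq w_i\bigotimes_{j\le m}\tfrac12\bigl([e_j]+T_\lambda\bar G_{ij}T_\lambda\bigr)\succeq w_i\bigotimes_{j\le m}T\bar G_{ij}T.\tag{5.1}$$
Every contributing label has $\sum_j\delta_{lj}^2\le CD$, by (3.6). Taking the maximum over these labels,
$$\operatorname{tr}M_m\le\max_l\prod_j(1+C\lambda^2\delta_{lj}^2)\le e^{C\lambda^2D}.\tag{5.2}$$

*Step 2: estimation.* Let $B$ be an operator on $H_j$ of Hilbert–Schmidt norm 1. Let $B_{00}=\langle e_j,Be_j\rangle$ and $x=(1-B_{00}^2)^{1/2}$. Write $\langle B,N_j\rangle=B_{00}+\zeta$. Under component $l$, Proposition 2 gives
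$$|\mathrm E\zeta|\le C\lambda\delta_{lj}x,\qquad\mathrm E\zeta^2\le C\lambda^2x^2.$$
For small $\lambda$ it follows that
$$\mathrm E\langle B,N_j\rangle^2\le1-\tfrac12x^2+C\lambda\delta_{lj}x\le1+C\lambda^2\delta_{lj}^2.$$
This bounds the norm of the second moment operator of $N_j$. Given the label, the $N_j$ are independent, so these norms multiply. For unit vectors $\phi,\phi'$, the variable $Q=\langle\phi,(N_1\otimes\cdots\otimes N_m)\phi'\rangle$ thus satisfies
$$\mathrm E\,W^\circ Q^2\le e^{C\lambda^2D}.\tag{5.3}$$
Fix $\lambda$ so that the bounds (5.2) and (5.3) are at most $e^{D/20}$.

Estimate $\langle\phi,M_m\phi'\rangle$ by averaging $W$ times $Q$, with $Q$ clipped at $\pm e^{D/4}$. By (5.3), clipping changes the mean of $W^\circ Q$ by at most $e^{-D/5}$. Using $W$ for $W^\circ$ then changes it by at most $e^{-D/4}$. Including sampling error, each entry is obtained within $3e^{-D/5}$.

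By induction and the lemma, $U_{m-1}\otimes H_m$ has dimension at most $\eta^{-1}e^{D/20+CL}$. The error in operator norm is therefore at most
$$3\eta^{-1}e^{CL-3KL/20}.$$
For any prescribed $\eta=e^{-O(L)}$ this is at most $\eta$ once $K$ is large. So the recursion can be carried out at cost $e^{O(L)}$.

*Step 3: decomposing the target.* Put $a_j=e_j+\bar b_{ij}$. Write $\psi_j=v_j^0+v_j^1$, with $v_j^0$ a multiple of $a_j$ and $v_j^1\perp a_j$. Both parts have norm at most 1, and $\|v_j^1\|\le C\kappa_j^{1+s}$ by Proposition 2(c). With $p=2/(1+s)<2$, (3.6) gives $\sum_j\|v_j^1\|^p\le CL$.

Expand $\bigotimes_j\psi_j=\sum_Rv_R$, where $v_R$ has factor $v_j^1$ for $j\in R$ and $v_j^0$ elsewhere. The $v_R$ are mutually orthogonal. Define
$$\pi_R=\prod_{j\in R}\tfrac12\|v_j^1\|,\qquad\mathcal R=\{R:\pi_R\ge e^{-C_3L}\}.$$
For large $C_3$,
$$\sum_{R\notin\mathcal R}\|v_R\|^2\le\sum_{R\notin\mathcal R}4^{|R|}\pi_R^2\le e^{-(2-p)C_3L}\prod_j(1+4\|v_j^1\|^p)\le e^{-4L}.\tag{5.4}$$
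Since $\sum_R\pi_R^p\le e^{CL}$, we have $|\mathcal R|\le e^{CL}$. Since $\pi_R\le2^{-|R|}$, every $R\in\mathcal R$ has $|R|\le CL$.

*Step 4: each remaining term is tracked.* The inequality $\bar\Gamma_{ij}\succeq2[\bar b_{ij}]$ implies
$$\bar G_{ij}\succeq[a_j],\qquad\bar G_{ij}\succeq\tfrac14\operatorname{diag}(1,\bar\Gamma_{ij}).$$
For the second bound, use $2|xy|\le\frac23x^2+\frac32y^2$ on the cross term. With Proposition 2(c) this gives $[\psi_j]\preceq C\bar G_{ij}$. Also $[v_j^0]\preceq[a_j]$, since $\|a_j\|\ge1$. Hence $[v_j^1]\preceq C\bar G_{ij}$.

Fix $R\in\mathcal R$. Let $u_j$ be the normalisation of $Tv_j^1$ for $j\in R$, and of $Ta_j$ otherwise. We have $\|Ta_j\|\ge1$ and $\|Tv_j^1\|\ge\frac12\lambda\|v_j^1\|$. By (5.1), the lemma applies with $\tilde u^m=u^m$ and
$$\beta=w_i(\lambda^2/C)^{|R|}\pi_R^2\ge e^{-CL}.$$
As $Tv_R$ is a multiple of $u^d$ of norm at most 1,
$$\operatorname{dist}(Tv_R,U_d)\le e^{CL}\sqrt\eta.\tag{5.5}$$

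*Step 5: undoing $T$.* Let $\Pi_t$ project onto the tensors with exactly $t$ factors in the spaces $H_j^0$, so that $T_z=\sum_tz^t\Pi_t$. For $R\in\mathcal R$,
$$\|T_2v_R\|^2\le4^{|R|}\prod_j(1+4\|\bar b_{ij}\|^2)\le e^{CL}.$$
The part of $v_R$ of degree above $t_0$ therefore has norm at most $2^{-t_0}e^{CL}$. Put
$$V=\sum_{t\le t_0}\Pi_tU_d.$$
The operator $\sum_{t\le t_0}(2/\lambda)^t\Pi_t$ maps $U_d$ into $V$, and maps $Tv_R$ to the part of $v_R$ of degree at most $t_0$. By (5.5),
$$\sum_{R\in\mathcal R}\operatorname{dist}(v_R,V)\le e^{CL}\bigl\{2^{-t_0}+(2/\lambda)^{t_0}\sqrt\eta\bigr\}.$$
Choose $t_0=O(L)$, and then $\eta=e^{-O(L)}$, to make this at most $e^{-2L}$. Neither choice involves $K$, which can now be fixed as in Step 2.

Telescoping gives $\|\sqrt{f_i}-\bigotimes_j\psi_j\|\le de^{-3L}\le e^{-2L}$. Together with (5.4), this shows $\operatorname{dist}(\sqrt{f_i},V)\le3e^{-2L}\le e^{-L}$.

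Finally, each $\Pi_t$ is a linear combination of the product operators $T_0,\ldots,T_d$, by interpolation. So the functions spanning $V$, their Gram matrix, and hence an orthonormal basis, can be computed as in Section 2. $\square$

## 6. Fitting the estimator

**6A. The two unknown numbers.** Under (U), the construction uses no feature of $\rho$ other than $\gamma(\xi)$ and $\gamma(2\xi)$. Run it for every pair of values on a grid of mesh $e^{-C_4L}$ in $[\frac12,1]^2$, and keep all the spaces produced.

Consider the grid point nearest the truth. Each draw from (3.2) or (3.3) is then within $Ce^{-C_4L}$ in total variation of the exact draw. A run makes at most $e^{CL}$ such draws, with $C$ independent of $C_4$. For large $C_4$, they can all be coupled to exact draws with probability at least $0.99$. The only other use of $\gamma$ is in the statistic $\chi$ of Section 4A, where this error is allowed.

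Thus in both cases we obtain a list of spaces of total dimension $n\le e^{CL}$. With probability at least $0.98$, every heavy $\sqrt{f_i}$ is within $e^{-L}$ of one of them. We do not need to know which.

**6B. Proof of the theorem.** Concatenate orthonormal bases of the spaces into a vector $\Phi(x)\in\mathbb R^n$. Let $\mathcal B$ be the convex set of positive semidefinite matrices of trace 1 that are block diagonal, with one block for each space. For $B\in\mathcal B$, the function $f_B=\Phi^{\mathsf T}B\Phi$ is a probability density.

Put $f_0=\|\Phi\|^2/n$ and $r_B=f_B/f_0\in[0,n]$, with $r_B=1$ where $\Phi=0$. With $\varepsilon_0=\varepsilon^2/32$, define
$$\hat f_B=f_0\{\varepsilon_0+(1-\varepsilon_0)r_B\},\qquad\ell_B=\log\{\varepsilon_0+(1-\varepsilon_0)r_B\}.$$

Each $\ell_B(x)$ is concave in $B$, with gradient of Hilbert–Schmidt norm at most $n/\varepsilon_0$. The set $\mathcal B$ has diameter at most 2, and projection onto it is an eigenvalue computation. After $N$ steps, averaged projected stochastic gradient ascent for $\int f\ell_B$ has expected shortfall from the maximum at most $2n/(\varepsilon_0\sqrt N)$; see Nemirovski et al. (2009). With $N$ polynomial in $n/\varepsilon_0$, it returns a matrix $\hat B$ whose shortfall is at most $\varepsilon_0$ with probability $0.99$. Our estimator is $\hat f=\hat f_{\hat B}$.

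For each heavy $i$, choose a unit vector $\phi_i$ in one of the spaces with $\|\phi_i-\sqrt{f_i}\|\le2e^{-L}$. Then $\int|\phi_i^2-f_i|\le4e^{-L}$. The mixture $f_*$ of the $\phi_i^2$, with the heavy weights renormalised, equals $f_{B^*}$ for some $B^*\in\mathcal B$. It satisfies
$$\int|f_*-f|\le6ke^{-L}.$$

Since $|\ell_{B^*}-\ell_{\hat B}|\le\log(n/\varepsilon_0)$ everywhere,
$$\int f_*\log\frac{f_*}{\hat f}=\int f_*\log\frac{f_*}{\hat f_{B^*}}+\int f_*(\ell_{B^*}-\ell_{\hat B})\le2\varepsilon_0+\varepsilon_0+6ke^{-L}\log(n/\varepsilon_0).$$
The neglected light components are thus charged only a factor $\log n=O(L)$. Take $L$ to be a sufficiently large multiple of $\log(dk/\varepsilon)$. Then the right side is at most $4\varepsilon_0$, and $6ke^{-L}\le\varepsilon/2$. Pinsker's inequality gives $\int|f_*-\hat f|\le(8\varepsilon_0)^{1/2}=\varepsilon/2$. The total cost is $e^{O(L)}=(dk/\varepsilon)^{O(1)}$. $\square$

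## 7. Supplementary remarks

**7A. The unknown density must be common to the coordinates.** Suppose each coordinate may have its own unknown noise density satisfying (U). The parity argument of Blum et al. (1994) then applies.

Let $\rho_0$ be logistic and $\rho_1=\frac12\{\rho_0(\cdot-1)+\rho_0(\cdot+1)\}$. Both satisfy (U) for a suitable $A$. Write $\rho_0(\cdot\mp1)=\rho_1(1\pm g)$, where $|g|\le1$ and $\int g\rho_1=0$. Fix a set $R$ of $t$ coordinates. On $R$, use noise $\rho_0$ and centres uniform on the sign vectors with product 1. Elsewhere, use noise $\rho_1$ and centre zero. This mixture has $k=2^{t-1}$ components and density
$$f_R=\rho_1^{\otimes d}\,(1+g_R),\qquad g_R(x)=\prod_{j\in R}g(x_j).$$
The $g_R$ are orthogonal in $L_2(\rho_1^{\otimes d})$ and bounded by 1. Testing against $g_R$ shows that distinct $f_R$ are at $L_1$ distance at least $c_0^t$, where $c_0=\int g^2\rho_1$.

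A statistical query method asks for means of functions bounded by 1, and receives them within a tolerance $\tau$. Answer each query by its mean under $\rho_1^{\otimes d}$. By Bessel's inequality, an answer is invalid for at most $\tau^{-2}$ sets $R$. The final output is within $c_0^t/3$ of at most one $f_R$. For uniformly random $R$, a method with $N$ queries therefore reaches this accuracy with probability at most
$$(N\tau^{-2}+1)\Big/\binom dt.$$
For $2\le k\le d$, an accuracy that is inverse polynomial in $k$ thus requires $N\tau^{-2}\ge d^{\Omega(\log k)}$.

**7B. Known densities that vary.** The proof under (K) uses $\rho$ one coordinate at a time. It applies unchanged when each coordinate has its own known density, taken from a fixed finite list satisfying (K). The obstruction in 7A comes from not knowing which density belongs to which coordinate.

**7C. What is not proved.** The exponent $C$ is large, and we make no claim of practical efficiency. The estimate is a genuine density, but it is not itself a mixture of $k$ translates. Noise densities with jumps, such as the uniform and the exponential, are not covered. For unknown noise we need the centres to lie in a fixed cube, which allows Euclidean distances of order $\sqrt d$, and the exponent depends on the side of that cube.
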